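\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\widehat{\mathbb R}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Poi}{Poi}
\allowdisplaybreaks

\begin{document}

\title[Poisson statistics with arbitrary site distribution]
{On Poisson statistics for the 1-D Anderson model with arbitrary site distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Poisson statistics for the unfolded eigenvalues of the 1D Anderson model, for every site distribution other than a point mass. No moment or regularity is assumed, and the convergence is uniform over the whole spectrum, edges included. For bounded potentials, Bernoulli among them, we also obtain a Minami inequality that loses only a constant, and the rate of convergence $N^{-1/2}$ up to a logarithm. The exponent $1/2$ is optimal in this class.
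\end{abstract}
\maketitle

\section{\bf Introduction}

This Note is concerned with the hypotheses under which the eigenvalues of the 1D Anderson model obey Poisson statistics. Our main result, Proposition \ref{P4} below, is that it suffices for the potential to be random. The Hamiltonian is
\begin{equation}\label{1.1}
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+v_n\psi_n,
\end{equation}
where the $v_n$ are IID with law $\mu$. Throughout, $\mu$ is not a point mass. We write $H_\Lambda$ for the Dirichlet restriction to an interval $\Lambda\subset\mathbb Z$, $H_N=H_{[1,N]}$, and $n_I(A)$ for the number of eigenvalues of a matrix $A$ in $I$. The density of states $\N(I)=\lim N^{-1}\E\, n_I(H_N)$ is a probability measure without atoms, whose support is $\Sigma=\supp\mu+[-2,2]$ (see \cite{CL}). The eigenvalues of $H_N$ lie in $\Sigma$ almost surely. The integrated density of states (IDS) is $\N(E)=\N((-\infty,E])$.

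If $\mu$ has a bounded density, one has Minami's inequality
\begin{equation}\label{1.2}
\E\big[n_I(H_N)(n_I(H_N)-1)\big]\le CN^2|I|^2,
\end{equation}
which together with localization gives Poisson statistics \cite{M}. See \cite{GK1,GK2} for unfolded eigenvalues and spectral edges in that setting. If $\mu$ is bounded and only H\"older,
\begin{equation}\label{1.3}
\mu(I)\le C|I|^\beta\quad\text{for all intervals }I,
\end{equation}
the bound in \cite{CGK} is $CN^2|I|^{2\beta}$. For such $\mu$, Bourgain \cite[Proposition 1]{B1} proved
\begin{equation}\label{1.4}
\P[n_I(H_N)\ge1]\le Ce^{-cN}+CN|I|.
\end{equation}
He deduced \eqref{1.2} with right side $CN^3|I|^{1+\beta}$ for $N\gtrsim\log\frac1{|I|}$, and then Poisson statistics. In \cite{B2} he treated Bernoulli potentials at certain small algebraic couplings. Klopp \cite{K} showed, for continuum models in the localized regime, that in 1D a Wegner estimate implies a Minami type estimate, with logarithmic losses and an additive error.

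The strongest result known to us is due to Han \cite{H}. If $\mu$ has compact support and $E_0$ is a fixed energy in the interior of $\Sigma$, then the points $N(\N(E)-\N(E_0))$, $E\in\operatorname{Spec}H_N$, converge to a Poisson process. That theorem does not cover unbounded potentials, spectral edges or moving energies, and it gives no rate.

We begin with an exact form of Wegner's estimate. The maps
\[
f_{E,v}(z)=\frac1{E-v-z},\qquad v\sim\mu,
\]
have a unique stationary measure $\nu_E$ on $\RR=\R\cup\{\infty\}$, and it has no atoms (see \S2). Let $H_N^{a,b}$ be $H_N$ with $a$ added to $v_1$ and $b$ added to $v_N$. For $I=(E_1,E_2]$, we speak of \emph{stationary boundary conditions} if $a\sim\nu_{E_2}$ and $b\sim\nu_{E_1}$ are independent of each other and of the potential.

\begin{proposition}\label{P1}
With stationary boundary conditions, $\E\,n_I(H_N^{a,b})=N\N(I)$ for all $N\ge1$.
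\end{proposition}

This is a finite volume counterpart of known formulas for the IDS in terms of stationary measures, in particular of the drift identity of \cite{H}, and we regard it as a tool. The next statement says that two eigenvalues in $I$ are never more likely, up to a constant, than two independent ones.

\begin{proposition}\label{P2}
Let $\mu$ have compact support. There are $C,m,\delta_0>0$, depending only on $\mu$, such that for every interval $I$ with $|I|\le\delta_0$, all $N,r\ge1$ and all $N'\ge N+m$,
\begin{equation}\label{1.5}
\P[n_I(H_N)\ge r+1]\le C\,\P[n_I(H_{N'})\ge1]\ \P[n_I(H_{N'})\ge r].
\end{equation}
With stationary boundary conditions,
\begin{equation}\label{1.6}
\P[n_I(H^{a,b}_N)\ge2]\le C\big(N\N(I)\big)^2.
\end{equation}
\end{proposition}

The same interval appears on both sides. This matters because $\N$ need not be a doubling measure. Combining with \eqref{1.4}, we remove the losses in the Minami estimate of \cite{B1}.

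\begin{corollary}\label{C3}
If $\mu$ has compact support and satisfies \eqref{1.3} for some $\beta>0$, then \eqref{1.2} holds for all $N$ and all intervals $I$.
\end{corollary}

We now drop all assumptions on $\mu$.

\begin{proposition}\label{P4}
Let $\mu$ be any probability measure on $\R$ other than a point mass. For each $N$, let an interval $I_N\subset\R$, bounded or not, be divided into intervals $I_N^1,\dots,I_N^r$, and assume
\[
N\N(I_N^i)\to t_i<\infty\qquad(1\le i\le r).
\]
Then the counts $n_{I_N^i}(H_N)$ converge jointly in law to independent Poisson variables with means $t_i$.
\end{proposition}

Nothing is assumed about the position of $I_N$. Thus, for any $u_N\in[0,1]$ with $Nu_N\to\infty$ and $N(1-u_N)\to\infty$, the points
\[
N(\N(E)-u_N),\qquad E\in\operatorname{Spec}H_N,
\]
converge to the Poisson process of intensity $1$ on $\R$. This includes the values of the IDS on spectral gaps. For $u_N=0$ or $1$, the limit is the Poisson process on a half-line. If the IDS has a finite derivative $k(E_0)$ at $E_0$, the points $N(E-E_0)$ converge to the Poisson process of intensity $k(E_0)$. So the Poisson theorems of \cite{B1} and \cite{H} are special cases.

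The proof uses neither localization nor a Lyapunov exponent. For comparison, the localization theorem for heavy tails in \cite{Hu} still requires a logarithmic moment condition. As in \cite{H} (and, for diffusions, \cite{AD}), we restart at a stopping time and divide the box into a bounded number of blocks. Our stopping time is different, and it is controlled by the concentration function of $\mu$ alone.

For bounded potentials, Proposition \ref{P2} gives a rate in total variation.

\begin{proposition}\label{P5}
{\rm(i)} Let $\mu$ have compact support, $I=(E_1,E_2]$, $|I|\le\delta_0$ and $q=\N(I)$. Then for $N\ge2$
\begin{equation}\label{1.7}
d_{TV}\big(n_I(H_N),\Poi(Nq)\big)\le C\big(\sqrt{q\log N}+q\log^3N+N^{-2}\big).
\end{equation}
{\rm(ii)} For every $\ve>0$ there are a compactly supported $\mu$, a sequence of $N\to\infty$, and intervals $I$ with $|I|\to0$ and $N\N(I)=1$, for which the left side of \eqref{1.7} is at least $N^{-1/2-\ve}$.
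\end{proposition}

On the scale of the mean spacing, the error in \eqref{1.7} is $O(N^{-1/2}\log^{1/2}N)$. It still tends to zero for windows containing $o(N/\log^3N)$ eigenvalues on average. The last section applies these estimates to the smallest spacing in the Bernoulli model.

\section{\bf Proof of Proposition \ref{P1}}

We view $\RR$ as the projective line, with the sine of the angle as metric $d$. An arc is a connected subset of $\RR$. The map $f_{E,v}$ is induced by the transfer matrix $\left(\begin{smallmatrix}0&1\\-1&E-v\end{smallmatrix}\right)$. Put $F_E^\ell=f_{E,v_\ell}\circ\dots\circ f_{E,v_1}$.

For $v\ne v'$, the map $f_{E,v}^{-1}f_{E,v'}$ is a nontrivial translation in the variable $z$, and $f_{E,v'}f_{E,v}^{-1}$ is one in the variable $1/z$. So the group generated by the transfer matrices is not compact and preserves no finite subset of $\RR$. Under these two conditions, and without any moment assumption, Furstenberg's theory gives the following \cite[Part A, Theorems II.4.1 and III.4.3]{BL}. There is a unique stationary measure $\nu_E$; it has no atoms; and $f_{E,v_1}\circ\dots\circ f_{E,v_\ell}(z)$ converges in probability, uniformly in $z$, to a random point with law $\nu_E$.

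\begin{lemma}\label{L6}
Let $E_j,E_j'\to E\in\R$ and $\ell_j\to\infty$, and let $z_j,z_j'\in\RR$ be independent of the potential. Then $(F^{\ell_j}_{E_j}z_j,F^{\ell_j}_{E_j'}z'_j)$ converges in law to $(Z,Z)$, where $Z\sim\nu_E$.
\end{lemma}

\begin{proof}
Fix $\ell$ and condition on everything except the last $\ell$ potential values. The two points are then images of two given points under compositions of $\ell$ maps with the same potential. As $j\to\infty$, both compositions approach the one at energy $E$, uniformly on $\RR$, in probability. Reverse the order of these $\ell$ variables and apply the result just quoted. For large $\ell$, both points are with high probability close to one random point with law $\nu_E$.
\end{proof}

Taking $z_j\sim\nu_{E_j}$ shows that $\nu_E$ is weakly continuous in $E$. Weak convergence to a measure without atoms is uniform on arcs. Hence, for every compact $J\subset\R$,
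\begin{equation}\label{2.1}
\sup\big\{|\P[F_E^\ell z\in U]-\nu_E(U)|:\ E\in J,\ z\in\RR,\ U\text{ an arc}\big\}\to0\quad(\ell\to\infty).
\end{equation}

Next we count the eigenvalues of $H_N^{a,b}$. Define
\[
g_0(E)=a,\quad g_k(E)=f_{E,v_k}(g_{k-1}(E)),\qquad h_{N+1}(E)=b,\quad h_k(E)=f_{E,v_k}(h_{k+1}(E)).
\]
For $1\le k\le N$ these are the $(k,k)$ entries of $(E-H^{a,0}_{[1,k]})^{-1}$ and $(E-H^{0,b}_{[k,N]})^{-1}$. Their poles are exactly the eigenvalues of these matrices, and they decrease between poles. The Schur complement of $E-H_N^{a,b}$ at the site $k$ is
\[
\phi_k(E)=E-v_k-g_{k-1}(E)-h_{k+1}(E).
\]
Let $I=(E_1,E_2]$, and suppose first that neither endpoint is a pole of any $g_k$ or $h_k$. Additivity of inertia gives
\begin{equation}\label{2.2}
n_I(H_N^{a,b})=n_I(H^{a,0}_{[1,k-1]})+n_I(H^{0,b}_{[k+1,N]})+D_k,
\end{equation}
where
\[
D_k=\one[\phi_k(E_2)\ge0]-\one[\phi_k(E_1)\ge0].
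\]
Now pass from $E_1-H_N^{a,b}$ to $E_2-H_N^{a,b}$ by changing one diagonal entry at a time, from left to right. At step $k$, the Schur complement at the site $k$ shows that the number of nonnegative eigenvalues increases by
\[
\xi_k=\one\big[v_k+g_{k-1}(E_2)+h_{k+1}(E_1)\in I\big].
\]
Therefore
\begin{equation}\label{2.3}
n_I(H_N^{a,b})=\sum_{k=1}^N\xi_k.
\end{equation}
Shifting $I$ by $t\downarrow0$ shows that \eqref{2.2} and \eqref{2.3} hold for all endpoints, if $g_k,h_k$ are given the value $+\infty$ at their poles. We will also use that a rank one perturbation changes $n_I$ by at most $1$.

With stationary boundary conditions, $v_k$, $g_{k-1}(E_2)$ and $h_{k+1}(E_1)$ are independent, with laws $\mu$, $\nu_{E_2}$ and $\nu_{E_1}$. So $\E\xi_k$ is a number $q$ that depends neither on $k$ nor on $N$. Since $|Nq-\E\,n_I(H_N)|\le2$, we get
\begin{equation}\label{2.4}
\E\xi_k=\N(I).
\end{equation}
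Proposition \ref{P1} follows.

Below, an energy is called \emph{exceptional} if it is an eigenvalue of some $H_\ell$ with positive probability. There are at most countably many such energies.

\section{\bf Proof of Proposition \ref{P2} and Corollary \ref{C3}}

We prove \eqref{1.5} for Dirichlet and for stationary boundary conditions at the same time, writing $H_N$ in both cases. Then \eqref{1.6} follows from Proposition \ref{P1}, with $r=1$ and $N'=N+m$.

Let $J=[\min\Sigma-1,\max\Sigma+1]$ and $\delta_0\le1$. If $I$ misses $\Sigma$, then $n_I(H_N)=0$ almost surely, so we may assume $I\subset J$. Exhausting $I$ from inside, with the boundary conditions kept fixed, we may assume that $I$ is compact. We may also assume that it is not a point, since eigenvalues are simple. Fix a non-exceptional $E_0\in I$. Let $\nu=\nu_{E_0}$, and let $\nu^*$ be the image of $\nu$ under $z\mapsto1/z$.

For $1\le k<N$ and $z\ne0,\infty$, put
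\[
\alpha_k(z)=\#\{E\in I:g_k(E)=z\},\qquad \beta_k(z)=\#\{E\in I:1/h_{k+1}(E)=z\}.
\]
Add to $H_N$ the rank one matrix $\left(\begin{smallmatrix}1/z&-1\\-1&z\end{smallmatrix}\right)$ on the sites $k,k+1$. The result splits into two blocks, which have $\alpha_k(z)$ and $\beta_k(z)$ eigenvalues in $I$. Hence
\begin{equation}\label{3.1}
|n_I(H_N)-\alpha_k(z)-\beta_k(z)|\le1.
\end{equation}
Consider the closed arcs $A_k=g_k(I)$. The eigenvalues of $H_N$ are the solutions of $g_N(E)=1/b$, so by monotonicity
\begin{equation}\label{3.2}
n_I(H_N)\ge2\ \Longrightarrow\ A_N=\RR.
\end{equation}
The maps $f_{E,v}(z)$ are uniformly Lipschitz in $(E,z)\in J\times\RR$ for $v\in\supp\mu$, so
\begin{equation}\label{3.3}
\operatorname{diam}A_k\le C^k|I|.
\end{equation}

The following deterministic lemma is the main step. It says that the arcs cannot fill up $\nu$ before they have captured a definite part of $\nu^*$.

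\begin{lemma}\label{L7}
There are $c,\delta_0>0$ with the following property. Let $E_0\in I\subset J$ with $|I|\le\delta_0$, let $a\in\R$, and let the potential take its values in $\supp\mu$. If $\nu(A_k)>1-c$, then $\nu^*(A_j)\ge c$ for some $1\le j<k$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples in which $I$ shrinks to a point $E\in J$, $\nu(A_k)\to1$ and $\max_{j<k}\nu^*(A_j)\to0$. By \eqref{3.3}, $k\to\infty$. Pass to a subsequence along which, for every $s\ge0$, $v_{k-s}\to w_s\in\supp\mu$ and $A_{k-s}\to Y_s$ in the Hausdorff metric. Write $f_v=f_{E,v}$. The $Y_s$ are closed arcs, and since $\nu_E$ has no atoms,
\[
Y_s=f_{w_s}(Y_{s+1}),\qquad \nu_E(Y_0)=1,\qquad \nu_E^*(Y_s)=0\quad(s\ge1).
\]

Let $S=\supp\nu_E$, an infinite set, and $S^*=\{1/z:z\in S\}$. For $v\in\supp\mu$, stationarity gives $f_vS\subset S$. The identity $f_v^{-1}(1/z)=1/f_v(z)$ then gives $f_v^{-1}S^*\subset S^*$. Since $Y_0\supset S$, every $Y_s$ contains $S$. For $s\ge1$ the interior of $Y_s$ misses $S^*$. So all these $Y_s$ lie in the closure $G$ of one component of $\RR\setminus S^*$. This $G$ is a proper arc, it contains $S$, and it meets $S^*$ only at its endpoints. We order $G$ by the orientation of the circle.

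Let $v\in\supp\mu$. The image under $f_v$ of the interior of $G$ is an open arc that misses $S^*$ and contains infinitely many points of $S$. Hence $f_v$ maps $G$ into itself, and it is increasing there. In particular it has a fixed point, so it is parabolic or hyperbolic. Thus it has a fixed point $p_v$ that attracts every point which is not fixed. As $S$ is closed, infinite and invariant, $p_v\in S$. Orbits of an increasing map are monotone, so for $u\in G$
\[
f_v(u)\le u\ \text{ if }u\ge\max S,\qquad f_v(u)\ge u\ \text{ if }u\le\min S.
\]

Write $Y_s=[u_s^-,u_s^+]$ for $s\ge1$. Since $u_s^\pm=f_{w_s}(u^\pm_{s+1})$, the sequence $u_s^+$ increases and $u_s^-$ decreases. Their limits $u^-<u^+$ are both fixed by $f_w$, where $w$ is any limit point of $(w_s)$. They are therefore the two roots of $z^2-(E-w)z+1$, and $u^-u^+=1$. The map $z\mapsto1/z$ reverses the orientation and exchanges $u^-$ and $u^+$, so it maps the arc $[u^-,u^+]\subset G$ onto itself. This arc contains $S$, hence also $S^*$. But $G$ contains only two points of $S^*$.
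\end{proof}

Choose $m$ so that the supremum in \eqref{2.1} is at most $c/2$ for $\ell\ge m$. Let $\sigma$ be the first $k\ge1$ with $\nu^*(A_k)\ge c$. The event $\{\sigma=k\}$ depends only on $a,v_1,\dots,v_k$. Let $\mathcal E_k$ be the event that there is an arc $U$ with $\nu(U)\ge c$ such that $\beta_k(z)\ge r$ for all $z\in U\setminus\{0,\infty\}$. It depends only on $v_{k+1},\dots,v_N,b$.

Suppose $n_I(H_N)\ge r+1$. By \eqref{3.2} and Lemma \ref{L7}, we have $\sigma<N$ and $\nu(A_\sigma)\le1-c$. For $z\notin A_\sigma\cup\{0,\infty\}$ we have $\alpha_\sigma(z)=0$, so $\beta_\sigma(z)\ge r$ by \eqref{3.1}. Thus $\mathcal E_\sigma$ occurs, and by independence
\begin{equation}\label{3.4}
\P[n_I(H_N)\ge r+1]\le\P[\sigma<N]\ \max_{k<N}\P[\mathcal E_k].
\end{equation}

To bound the first factor, extend the box to $[1,N']$ and condition on $a,v_1,\dots,v_k$, where $\sigma=k<N$. Let $z=1/h_{k+1}(E_0)$, computed in the longer box. Almost surely $z\ne0,\infty$. Since $N'-k\ge m$, we have $z\in A_k$ with probability at least $c/2$. In that case $\alpha_k(z)\ge1$ and $\beta_k(z)\ge1$ in the longer box, so $n_I(H_{N'})\ge1$ by \eqref{3.1}. Hence
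\[
\P[\sigma<N]\le\tfrac2c\,\P[n_I(H_{N'})\ge1].
\]

For the second factor, place the block $[k+1,N]$ at the right end of a box of length $N'$, with at least $m$ new sites on its left. On $\mathcal E_k$, the value $z=g(E_0)$ produced by the new sites lies in $U$ with conditional probability at least $c/2$. Then $\alpha(z)\ge1$ and $\beta(z)\ge r$, so the new box has at least $r$ eigenvalues in $I$. Hence
\[
\P[\mathcal E_k]\le\tfrac2c\,\P[n_I(H_{N'})\ge r].
\]
This proves Proposition \ref{P2}.

\medskip
\noindent{\bf Proof of Corollary \ref{C3}.}
Since $n_I(H_N)\le N$, we may assume that $|I|$ is small and $I\subset J$. By \eqref{3.2} and \eqref{3.3}, two eigenvalues in $I$ are possible only if $N\gtrsim\log\frac1{|I|}$. In that case there is $N_*$ with $N\le N_*\le CN$ such that \eqref{1.4} gives $\P[n_I(H_\ell)\ge1]\le C\ell|I|$ for all $\ell\ge N_*$. Iterating \eqref{1.5} with the lengths $N_*+m,N_*+2m,\dots$, we obtain
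\[
\P[n_I(H_N)\ge r]\le(C_1N|I|)^r\qquad(2\le r\le N).
\]
Summing over $r$ gives \eqref{1.2} when $C_1N|I|\le\frac12$. For larger $N$, delete sites so as to leave $K\lesssim N|I|$ blocks which satisfy this condition. By \eqref{2.2}, $n_I(H_N)$ is at most $K$ plus the sum of the block counts. Each block count has bounded second moment, so $\E\,n_I(H_N)^2\le CK^2$. \qed

\section{\bf Proof of Proposition \ref{P4}}

All boxes in this section have Dirichlet boundary conditions. It suffices to show that every subsequence of $N$ has a further subsequence along which the conclusion holds. We mostly omit the index $N$, and put $t=\sum t_i$.

\medskip
\noindent{\bf 1. Reduction to three cases.}
Replace $I$ by the convex hull of $I\cap\Sigma$; if this is empty, there is nothing to prove. For fixed $N$, we can then move the endpoints and division points so that they are finite and non-exceptional and all intervals are open on the left and closed on the right. This can be done while changing the counts with probability $o(1)$ and the numbers $N\N(I^i)$ by $o(1)$. So we may assume $I=(E_1,E_2]$, with $\operatorname{dist}(E_i,\Sigma)\to0$ and $E_i\to e_i\in[-\infty,\infty]$. Since $\N(I)\to0$, the interval $(e_1,e_2)$ misses $\Sigma$. This leaves three cases:
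\begin{itemize}
\item[(a)] $e_1=e_2\in\R$;
\item[(b)] $e_1=e_2=\pm\infty$;
\item[(c)] $(e_1,e_2)$ is a bounded gap of $\Sigma$.
\end{itemize}
As $\mu$ is not a point mass, there are $\rho,c_0>0$ such that
\begin{equation}\label{4.1}
\mu([x,x+\rho])\le1-c_0\qquad\text{for all }x\in\R.
\end{equation}
In case (c), $\mu$ has mass on both sides of $(e_1-2,e_2+2)$ and none inside. In that case we can and do take $\rho=3$.

\begin{lemma}\label{L8}
Let $E,E'\in[E_1,E_2]$ depend on $N$. Let $g$ and $h$ come from two independent boxes whose lengths tend to infinity with $N$. Let $v\sim\mu$ be independent of them, and $\phi(E)=E-v-g(E)-h(E)$. Then
\begin{equation}\label{4.2}
\P\big[|h(E)-h(E')|>\rho\big]\to0,\qquad
\P\big[\one[\phi(E)\ge0]\ne\one[\phi(E')\ge0]\big]\to0.
\end{equation}
\end{lemma}

\begin{proof}
In case (a), Lemma \ref{L6} shows that $(g(E),g(E'),h(E),h(E'))$ converges in law to $(Z,Z,Z',Z')$, where $Z,Z'\sim\nu_{e_1}$ are independent. Almost surely $Z,Z'$ are finite and $e_1-v-Z-Z'\ne0$. Both claims follow.

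In case (b), let $R=2/\rho$ and $\eta=\mu\{v:|E-v|\le R+1/R\}$, so that $\eta\to0$. The event $|g_k(E)|>R$ means that $|E-v_k-g_{k-1}(E)|<1/R$. Distinguishing whether or not $|g_{k-1}(E)|\le R$, and using \eqref{4.1}, we get
\[
\P[|g_k(E)|>R]\le\eta+(1-c_0)\,\P[|g_{k-1}(E)|>R].
\]
As $g_0=0$, these probabilities are at most $\eta/c_0$ for all $k$. One more step of the recursion gives $g(E)\to0$ in probability. The same holds for $h$ and for $E'$. So $\phi(E)$ and $\phi(E')$ tend in probability to the same infinity.

In case (c), we may assume $E\to e\in[e_1,e_2]$. For $v\in\supp\mu$ we have $|e-v|\ge2$, so $f_{e,v}$ maps $[-1,1]$ into itself. Hence $\nu_e$ is carried by $(-1,1)$. By Lemma \ref{L6}, with probability tending to one, $|g(E)|<1$ and $|h(E)|<1$, and $\phi(E)$ has the sign of $e-v$. That is also the sign of $e_1-v$. The same holds for $E'$, and $\rho=3$.
\end{proof}

The lengths in Lemma \ref{L8} are arbitrary, so \eqref{4.2} is uniform over lengths at least $\sqrt N$.

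\medskip
\noindent{\bf 2. The mean.}
Let $I'$ be $I$ or one of the $I^i$. By \eqref{2.2} and \eqref{4.2}, there is $\ve_N\to0$ such that
\[
|\E\,n_{I'}(H_{2\ell+1})-2\,\E\,n_{I'}(H_\ell)|\le\ve_N\qquad(\ell\ge\sqrt N).
\]
Apply this to the lengths $2^j(\ell+1)-1$, divide by $2^{j+1}$, and sum over $j\ge0$. The result is
\begin{equation}\label{4.3}
|\E\,n_{I'}(H_\ell)-(\ell+1)\N(I')|\le\ve_N\qquad(\ell\ge\sqrt N).
\end{equation}

\medskip
\noindent{\bf 3. Two eigenvalues in one block.}
Fix an integer $K$, let $\ell=N/K+O(1)$, and put $X=n_I(H_\ell)$. We claim that
\begin{equation}\label{4.4}
\E(X-1)_+\le\frac{4t^2}{c_0K^2}+o(1).
\end{equation}

We work in the box $[1,2\ell+1]$, and put $Y=n_I(H_{2\ell+1})$ and $x_k(E)=E-g_k(E)$. Call $k\ge1$ \emph{critical} if
\[
n_I(H_k)\ge2,\qquad\text{or}\qquad n_I(H_k)=1\ \text{ and }\ x_k(E_1)-x_k(E_2)\le\rho.
\]
Let $\sigma$ be the first critical $k$. The event $\{\sigma=k\}$ depends only on $v_1,\dots,v_k$.

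Suppose that $k\le\ell$ is critical and $Y=0$. Apply \eqref{2.2} at the site $k+1$, and write $h=h_{k+2}$. We must have $n_I(H_k)=1$, no eigenvalue in $I$ for the block on the right, and $D_{k+1}=-1$. The last condition reads
\[
x_k(E_2)-h(E_2)<v_{k+1}\le x_k(E_1)-h(E_1).
\]
Since $h$ has no pole in $I$, we have $h(E_1)\ge h(E_2)$. So $v_{k+1}$ is confined to an interval of length at most $\rho$, determined by the other sites. By \eqref{4.1}, $\P[Y\ge1\mid\sigma=k]\ge c_0$. With \eqref{4.3}, this gives
\begin{equation}\label{4.5}
\P[\sigma\le\ell]\le\frac{\E Y}{c_0}\le\frac{2t}{c_0K}+o(1).
\end{equation}

Next suppose $\sigma=k\le\ell$, and apply \eqref{2.2} at the site $k$. We claim that
\[
(Y-1)_+\le R_k:=n_I(H_{[k+1,2\ell+1]})+\one\big[h_{k+1}(E_1)-h_{k+1}(E_2)>\rho\big].
\]
This is clear if $n_I(H_{k-1})=0$, which includes the case $k=1$. Otherwise, as $k-1$ is not critical, $n_I(H_{k-1})=1$ and $x_{k-1}(E_1)-x_{k-1}(E_2)>\rho$. Then $D_k=1$ forces
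\[
h_{k+1}(E_1)-h_{k+1}(E_2)>x_{k-1}(E_1)-x_{k-1}(E_2)>\rho,
\]
and the claim follows. Now $R_k$ is independent of $\{\sigma=k\}$. By \eqref{4.2} and \eqref{4.3}, $\E R_k\le2t/K+o(1)$, uniformly in $k\le\ell$. Together with \eqref{4.5},
\[
\E\big[(Y-1)_+\one[\sigma\le\ell]\big]\le\frac{4t^2}{c_0K^2}+o(1).
\]
Finally, $X\ge2$ implies $\sigma\le\ell$, and $X\le Y-D_{\ell+1}$ by \eqref{2.2}. Hence
\[
(X-1)_+\le(Y-1)_+\one[\sigma\le\ell]+|D_{\ell+1}|.
\]
Since $\E|D_{\ell+1}|\to0$ by \eqref{4.2}, we obtain \eqref{4.4}.

\medskip
\noindent{\bf 4. Conclusion.}
Delete $K-1$ sites from $[1,N]$, one after another, leaving $K$ independent blocks of length $N/K+O(1)$. By \eqref{2.2} and \eqref{4.2}, with probability $1-o(1)$ each $n_{I^i}(H_N)$ is the sum of the corresponding block counts.

Let $X^1,\dots,X^r$ be the counts of one block and $X=\sum X^i$. By \eqref{4.3}, $\E X^i=t_i/K+o(1)$. By \eqref{4.4}, $\E[X\one[X\ge2]]=O(K^{-2})+o(1)$. So for $z_1,\dots,z_r\in[0,1]$,
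\[
\E\prod_iz_i^{X^i}=1+\frac1K\sum_it_i(z_i-1)+O(K^{-2})+o(1).
\]
Multiply over the blocks, and let first $N\to\infty$ and then $K\to\infty$. The joint generating function of the $n_{I^i}(H_N)$ tends to $\exp\sum t_i(z_i-1)$. This proves Proposition \ref{P4}.

\section{\bf Proof of Proposition \ref{P5}}

Let $J$ be as in \S3. We may assume that $I=(E_1,E_2]\subset J$ and that $N$ is large.

We use the uniform large deviation theorem for the entries of the transfer matrix $T_M(E)$ over $M$ sites \cite{T}. The Lyapunov exponent satisfies $\gamma(E)\ge\gamma_0>0$ on $J$. For every $\ve>0$ there is $\kappa>0$ such that, for large $M$, all $E\in J$ and all unit vectors $x,y$,
\[
\P\Big[\big|\tfrac1M\log|\langle T_M(E)x,y\rangle|-\gamma(E)\big|>\ve\Big]\le e^{-\kappa M}.
\]
Take $\ve=\gamma_0/4$. If the unit vectors $x,x',y$ represent $z,z'$ and the direction orthogonal to $w$, then
\[
d(F_E^Mz,F_E^Mz')\le\frac1{\|T_Mx\|\,\|T_Mx'\|},\qquad d(F_E^Mz,w)=\frac{|\langle T_Mx,y\rangle|}{\|T_Mx\|}.
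\]
So for given $z,z',w$, outside an event of probability $Ce^{-\kappa M}$,
\begin{equation}\label{5.1}
d(F_E^Mz,F_E^Mz')\le e^{-\gamma_0M}<e^{-3\ve M}\le d(F_E^Mz,w).
\end{equation}

Let $M=\lceil C_2\log N\rceil$ with $C_2$ large. The variable $\xi_k$ in \eqref{2.3} is the indicator that $g_{k-1}(E_2)$ lies in the interval $I-v_k-h_{k+1}(E_1)$. Condition on everything except $v_{k-M},\dots,v_{k-1}$, and apply \eqref{5.1} with $w$ either endpoint of this interval. We obtain the following.

\smallskip
\noindent$(*)$ {\it Changing the box, the potential and the boundary condition to the left of $k-M$, independently of the other sites, changes $\xi_k$ with probability at most $N^{-10}$. The same holds to the right of $k+M$.}
\smallskip

Let $\tilde\xi_k$ be $\xi_k$ computed in the Dirichlet box $[k-M,k+M]$. By $(*)$, it differs from $\xi_k$ with probability at most $2N^{-10}$ in any box containing this one. By \eqref{2.4},
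\[
\tilde q:=\E\tilde\xi_k=q+O(N^{-10}).
\]

\medskip
\noindent{\bf 1. The boundary.}
For a random boundary condition $b'$ independent of the potential, put $\pi(b')=\P[n_I(H_{2M}^{0,b'})\ge1]$. By $(*)$ and \eqref{2.3}, for the $\xi_k$ of $H_N$,
\[
\P\Big[\sum_{k\le M}\xi_k\ge1\Big]\le\pi(b')+N^{-9}.
\]
By reflection symmetry, the same bound holds for the sum over $k>N-M$. Let $a,b$ be the stationary boundary conditions and $\pi_I=\min\{\pi(0),\pi(a),\pi(b)\}$.

Delete the middle site from $H^{a,b}_{4M+1}$. If both halves have an eigenvalue in $I$, then so does the whole, by \eqref{2.2}. Proposition \ref{P1} therefore gives $\pi(a)\pi(b)\le(4M+1)q$, and so
\begin{equation}\label{5.2}
\pi_I\le\sqrt{(4M+1)q}.
\end{equation}
Thus
\begin{equation}\label{5.3}
\P\Big[n_I(H_N)\ne\sum_{M<k\le N-M}\tilde\xi_k\Big]\le2\pi_I+CN^{-9}.
\end{equation}
In particular,
\begin{equation}\label{5.4}
\P[n_I(H_N)\ge1]\le Nq+2\pi_I+CN^{-9}.
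\end{equation}
The condition $|I|\le\delta_0$ has not been used so far.

\medskip
\noindent{\bf 2. The bulk.}
For $0<l-k\le2M$, compare with the box $[k-M,k+3M]$ with stationary boundary conditions. By $(*)$, \eqref{2.3} and \eqref{1.6},
\[
\E\,\tilde\xi_k\tilde\xi_l\le CM^2q^2+4N^{-10}.
\]
Also, $\tilde\xi_k$ is independent of $(\tilde\xi_l)_{|l-k|>2M}$. For $W=\sum_{k\in\Lambda}\tilde\xi_k$, the Chen--Stein theorem \cite[Theorem 1]{AGG} states that
\[
d_{TV}(W,\Poi(\E W))\le\min\Big(1,\frac1{\E W}\Big)\Big(\sum_{|k-l|\le2M}\tilde q^2+\sum_{0<|k-l|\le2M}\E\,\tilde\xi_k\tilde\xi_l\Big),
\]
where $k,l\in\Lambda$. If $\Lambda\subset[1,N]$ and $|\Lambda|\ge N-4M$, then $|\E W-Nq|\le4Mq+O(N^{-9})$, and we get
\begin{equation}\label{5.5}
d_{TV}(W,\Poi(Nq))\le C(M^3q+N^{-8}).
\end{equation}
Part (i) follows from \eqref{5.2}, \eqref{5.3} and \eqref{5.5}.

\medskip
\noindent{\bf 3. Optimality of the exponent.}
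Let $0<\ve<\frac12$. With $\eta$ small and $\lambda$ large, take
\[
\mu=\eta\,\delta_0+(\tfrac12-\eta)\,\delta_\lambda+\tfrac12\,\mathrm{Leb}|_{[\lambda,\lambda+1]},
\]
where $\delta_0,\delta_\lambda$ here denote point masses. Call a site \emph{free} if its value is drawn from the last component. For a large integer $\ell$, put
\[
E_*=-1/\lambda,\qquad B=\lambda+3,\qquad\delta=(2B)^{-2\ell},\qquad I^0=(E_*-\delta,E_*+\delta].
\]
We first show that
\begin{equation}\label{5.6}
\N(I^0)\le C_3(\tfrac12+2\sqrt\eta)^{2\ell}.
\end{equation}

Consider a site $x$ at distance more than $\ell$ from the ends of a long box, and the expected spectral weight of $I^0$ at $x$. Suppose that $[x-\ell,x+\ell]$ contains two free sites $i<j$ with no zero of the potential between them. Let $\psi$ be an eigenvector with eigenvalue $E\in I^0$. Between $i$ and $j$ we have $|v_n-E|>2$, so $|\psi_{i+1}|\le\max(|\psi_i|,|\psi_j|)$ by the maximum principle. One-step transfer matrices have norm at most $B$, whence
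\[
|\psi_x|^2\le2B^{2\ell}(|\psi_i|^2+|\psi_j|^2).
\]
By spectral averaging \cite{CGK}, the spectral weight of $I^0$ at a free site, averaged over the value at that site, is at most $|I^0|$. So these configurations contribute at most $8B^{2\ell}\delta=8\cdot4^{-\ell}$.

In the remaining configurations, the number of free sites in $[x-\ell,x+\ell]$ exceeds the number of zeros by at most one. Apply Markov's inequality to $\sqrt\eta$ raised to the difference of these numbers. The probability is at most $\eta^{-1/2}(\frac12+\frac32\sqrt\eta)^{2\ell+1}$. Averaging over $x$ proves \eqref{5.6}.

Let $N$ be the integer part of the reciprocal of the right side of \eqref{5.6}. Put $E_1=E_*-\delta$, and choose $E_2\ge E_*+\delta$ so that $I=(E_1,E_2]$ satisfies $N\N(I)=1$. Since $E_*$ is interior to $\Sigma$, $|I|\to0$ as $\ell\to\infty$.

Next we bound $\P[\xi_1=1]$ from below. Let $\theta=(\lambda-2)^{-2}$, and let $\ell'$ be the least integer with $\theta^{\ell'}<\delta/4$. Since $f_{E_*,\lambda}(E_*)=E_*$, the map $f_{E_1,\lambda}$ sends $[-1,1]$ into itself and satisfies there
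\[
|f_{E_1,\lambda}(z)-E_*|\le\theta(|z-E_*|+\delta).
\]
Suppose that $v_1=0$, $v_2=\dots=v_{\ell'+1}=\lambda$ and $|h_{\ell'+2}(E_1)|\le1$. Then $|h_2(E_1)-E_*|\le2\theta^{\ell'}+\delta/2<\delta$, so $\xi_1=1$. Whatever the later sites are, at least one of the values $v_{\ell'+2}\in\{0,\lambda\}$ gives $|h_{\ell'+2}(E_1)|\le1$. Hence
\[
p:=\P[\xi_1=1]\ge\eta^2(\tfrac12-\eta)^{\ell'}.
\]
As $\ell\to\infty$, $\ell'/\ell$ tends to $\log(2B)/\log(\lambda-2)$, which is close to $1$ for large $\lambda$. So if $\eta$ is small and $\lambda$ is large, then $p\ge N^{-1/2-\ve/2}$ for large $\ell$.

By $(*)$, up to probability $N^{-10}$ we may compute $\xi_1$ in the box $[1,M+1]$. It is then independent of $W=\sum_{2M+1<k\le N-M}\tilde\xi_k$. From \eqref{2.3} and \eqref{5.5},
\[
\P[n_I(H_N)=0]\le(1-p)\,\P[W=0]+CN^{-9}\le(1-p)e^{-1}+CN^{-1}\log^3N.
\]
This is less than $e^{-1}-N^{-1/2-\ve}$ for large $N$, which proves (ii).

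\section{\bf Remarks on the Bernoulli case}

Let the $v_n$ take two values, with any probabilities and at any nonzero coupling. Propositions \ref{P2}, \ref{P4} and \ref{P5}(i) all apply. For instance, $N\N(\min\operatorname{Spec}H_N)$ converges in law to an exponential variable of mean one.

It was shown in \cite[Proposition 6]{B1} that with high probability the eigenvalues are $N^{-C}$ separated, for some constant $C$. After unfolding, we obtain separation of order $N^{-2}$, which is the order of the smallest gap between $N$ independent uniform points.

\begin{proposition}\label{P9}
Let $\mu$ have compact support, and let $\lambda_1<\dots<\lambda_N$ be the eigenvalues of $H_N$, $N\ge2$. For all $s>0$,
\[
\P\Big[\min_j\big(\N(\lambda_{j+1})-\N(\lambda_j)\big)\le sN^{-2}\Big]\le Cs+CN^{-1}\log^{3/2}N.
\]
\end{proposition}

\begin{proof}
We may assume that $N$ is large and $N^{-1}\le s\le1$. Put $q=2sN^{-2}$, and consider the nonempty intervals
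\[
I=\{E\in(\min J,\max J]:\ iq/2<\N(E)\le iq/2+q\},\qquad i\in\mathbb Z.
\]
There are $O(1/q)$ of them, each has $\N(I)\le q$, and no energy lies in more than two. On the event in question, one of them contains two eigenvalues.

Only $O(1)$ of these intervals are longer than $\delta_0$. By \eqref{5.2} and \eqref{5.4}, they contribute $O(N^{-1}\log^{1/2}N)$. For the others, apply \eqref{1.5} and then \eqref{5.4} at the length $N+m$. Their contribution is at most
\[
C\sum_I\big(N^2q^2+\pi_I^2+N^{-18}\big).
\]
Now $\sum_I\pi_I\le\sum_I\E\,n_I(H_{2M})\le4M$. So \eqref{5.2} gives $\sum_I\pi_I^2\le CM^{3/2}\sqrt q$, and the proposition follows.
\end{proof}

The IDS is H\"older continuous, with some exponent $\alpha>0$ \cite{CKM}. Hence the separation in \cite{B1} holds with any $C>2/\alpha$.

Some points are not settled here. The example in Proposition \ref{P5}(ii) has a continuous component, and we have not proved that the exponent $1/2$ is optimal among Bernoulli laws. We do not know whether the logarithms in \eqref{1.7} are needed. For unbounded potentials we prove the limit theorem, but no rate and no analogue of Proposition \ref{P2}.

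\end{document}
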